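# Existence of Calibrated Local Stochastic Volatility Models with Correlated and Non-Markovian Variance

Claude

*Autonomous unpublished manuscript*

**Abstract.** A local stochastic volatility model multiplies a given variance process by a leverage function of time and spot price. Calibration to European options leads to a singular McKean–Vlasov equation, whose diffusion coefficient contains a conditional expectation given the spot itself. We prove that this equation has a strong solution on every finite horizon, from a deterministic initial price, when: (i) the variance lies between two arbitrary positive constants, and (ii) the spot–variance correlation stays away from $\pm1$. Under mild regularity conditions, the variance may be a diffusion, a jump process or a rough non-Markovian process. No smallness condition is imposed. The variance is treated as a major agent and the spot as a generic minor agent, so that the conditional density of the spot solves a Fokker–Planck equation with random coefficients. The consistency condition is then solved by combining: (i) a Lipschitz approximation in which the leverage is a feedback on the pricing error, and (ii) two entropy inequalities, for a fine and a coarse conditioning.

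## 1. Introduction

Local stochastic volatility (LSV) models are a standard tool for pricing equity and foreign exchange derivatives [8, 15]. Given a variance process $v$ and the local volatility $\sigma$ of Dupire [6], one seeks a price process satisfying

$$
dS_t=S_t\,\sigma(t,\log S_t)\,\frac{\sqrt{v_t}}{\sqrt{\mathbb E[v_t\mid S_t]}}\,dB_t. \tag{1.1}
$$

This form is dictated by Gyöngy's mimicking theorem [9] and the requirement that $S$ reproduce the market prices of European options. The coefficient is not weakly continuous in the joint law of $(S_t,v_t)$, so standard McKean–Vlasov theory [19] does not apply. Whether a solution exists is a long-standing open problem; see [7, 8, 10, 14].

Several special cases are known. Abergel and Tachet [1] obtained short-time solutions of the associated PDE in a perturbative regime. Jourdain and Zhou [10] treated a finite-state variance under a condition on the spread of its values. Mustapha [17] proved strong existence and uniqueness for a finite-valued variance with small range. Lacker, Shkolnikov and Zhang [14] constructed stationary solutions with independent driving noises, and Djete [5] treated diffusion factors under structural restrictions on the coefficients. Regularized and time-discretized versions are studied in [3, 7]. To our knowledge, no earlier result covers a general variance of arbitrary range on an arbitrary horizon.

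Our approach comes from the mean field games with a major agent of Nourian and Caines [18]. They condition on the noise of the major agent. The law of a minor agent then solves a Fokker–Planck equation with random, possibly non-Markovian, coefficients, and a consistency condition closes the system. We use this decomposition with the variance in the role of the major agent. In [18] the system is closed by a contraction under a gain condition. Without such a condition, compactness is difficult to obtain in the presence of conditioning, as explained in [4]. Here it comes from entropy dissipation.

The paper establishes the following.

- Equation (1.1) has a strong solution for every horizon and every ratio between the bounds on $v$ (Theorem 6.3).
- The correlation may be random, and $v$ need not be Markovian or a semimartingale. Rough volatility models with an arbitrary floor and cap are included. With zero correlation, $v$ need only be progressively measurable.
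- The solution is a subsequential limit of Lipschitz McKean–Vlasov models, whose put prices per unit strike are within $O(\epsilon)$ of the market (Theorem 4.1).

The mechanism can be seen formally at zero correlation. Let $\rho$ be the conditional density of the log-price, $\ell$ the leverage, and $u=v\ell\rho$. The leading part of the entropy dissipation is

$$
\mathbb E\int u_x\,\frac{\rho_x}{\rho}=\mathbb E\int\frac{u_x^2}{u}-\int(\mathbb Eu)_x\,(\log\ell)_x ,
$$

because $\ell$ is not random. Calibration prescribes $\mathbb Eu$ in terms of market data, so the last term is of lower order. Correlation creates a further term in $|(\log \ell)_x|^2$ with the wrong sign. We absorb it with a second entropy, in which only a rounded value of the current variance is observed.

Entropy methods are classical for cross-diffusion systems [11], and the closest precedents for our estimates are the energy and regularity estimates in [10, 14]. We also use the mollification argument of Kurtz and Xiong [13], Minty's monotonicity argument [16], and the test functions of Yamada and Watanabe [20].

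Section 2 formulates the problem. Section 3 studies the conditional density for a fixed leverage, and Section 4 introduces the approximation. Section 5 proves the uniform entropy estimate, Section 6 proves existence, and Section 7 concludes. Technical proofs are in the appendices.

### 1.1. Notation and Terminology

Integrals without a stated variable are over $x\in\mathbb R$, and $\|\cdot\|$ is the norm of $L^2(\mathbb R)$. A subscript $x$ denotes a spatial derivative and a dot denotes a time derivative. We put $\mathcal D=\partial_{xx}+\partial_x$. Quotients by a density are set to zero where that density vanishes. Unless stated otherwise, positive constants $c,C,c_i,C_i$ depend only on $T$, $S_0$ and the bounds $v_\pm,\sigma_\pm,r_*$ introduced below.

## 2. Problem Formulation

Let $(\Omega^0,\mathbb G,\mathbb P^0)$ be a filtered probability space satisfying the usual conditions. It carries a $\mathbb G$-Brownian motion $W^0$ and progressively measurable processes $v$ and $r$. We call it the *environment*. Let $W$ be a Brownian motion on a second space. We work on the product, with the augmented product filtration, and set

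$$
dB_t=r_t\,dW^0_t+\sqrt{1-r_t^2}\,dW_t .
$$

Fix $T<\infty$ and $S_0>0$. The market is described by the local volatility model

$$
d\hat X_t=-\tfrac12\sigma^2(t,\hat X_t)\,dt+\sigma(t,\hat X_t)\,dW_t,\qquad \hat X_0=\log S_0. \tag{2.1}
$$

We seek a deterministic leverage function $\ell$ and a positive adapted process $S=e^X$, starting from $S_0$, such that

$$
dS_t=S_t\sqrt{v_t\,\ell(t,X_t)}\,dB_t, \tag{2.2}
$$

$$
\ell(t,X_t)\,\mathbb E[v_t\mid X_t]=\sigma^2(t,X_t)\quad\text{a.s., for a.e. }t. \tag{2.3}
$$

Together, these equations are (1.1).

### 2.1. Assumptions

**(A1)** There are constants with $0<v_-\le v_t\le v_+<\infty$ and $|r_t|\le r_*<1$. We take $v_-<v_+$.

**(A2)** The function $\sigma$ is Borel and $0<\sigma_-\le\sigma\le\sigma_+<\infty$. Equation (2.1) has a weak solution with densities $p_t$, $t>0$, and $p$ is bounded away from zero on compact subsets of $(0,T]\times\mathbb R$. For a.e. $t$, the functions $p_t$ and $\sigma^2p_t$ are weakly differentiable, and

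$$
\int_0^T t\,J(t)\,dt<\infty,\qquad J(t):=\int\frac{|p_x|^2+|(\sigma^2p)_x|^2}{p}.
$$

**(A3)** Either $r\equiv0$, or for every $\delta>0$ there is a $\mathbb G$-adapted càdlàg process $v^\delta$ with $|v-v^\delta|\le\delta$ whose total variation on $[0,T]$ has finite expectation.

The following proposition, proved in Appendix C, shows that (A2) and (A3) hold in the usual models.

**Proposition 2.1.**

(i) *(A2) holds if $\sigma$ is bounded, bounded away from zero, and Lipschitz in $x$ uniformly in $t$.*

(ii) *(A3) holds if $v$ is càdlàg with integrable variation. It also holds if, for some $\gamma\in(0,1)$, the $\gamma$-Hölder seminorm of $v$ has a finite moment of order $1/\gamma$.*

Thus one may take $v=f(Y)$, with $f$ Lipschitz and valued in $[v_-,v_+]$. The factor $Y$ may be a finite-state Markov chain, an Ornstein–Uhlenbeck or square-root diffusion, or a Riemann–Liouville fractional Brownian motion of any Hurst index.

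## 3. A Preliminary Fokker–Planck Equation with Random Coefficients

In this section the leverage is fixed. Let $s\in(0,T)$. Let $\theta$ be a bounded Borel function on $[s,T]\times\mathbb R$, Lipschitz in $x$ uniformly in $t$, and put

$$
\ell=e^\theta,\qquad \lambda=\theta_x,\qquad a=v\ell .
$$

Let $\xi$ be measurable with respect to $(W_t)_{t\le s}$, with finite second moment and a density in $L^2(\mathbb R)$. Consider

$$
dX_t=-\tfrac12a(t,X_t)\,dt+\sqrt{a(t,X_t)}\,dB_t,\qquad X_s=\xi. \tag{3.1}
$$

The three lemmas below assume (A1) and are proved in Appendices A and B.

**Lemma 3.1.** *The conditional law of $X_t$ given the environment has an adapted density $\rho_t$ with $\mathbb E\int_s^T\|\rho_t\|_{H^1}^2dt<\infty$. With $u=a\rho$, it satisfies*

$$
d\rho=\tfrac12\mathcal Du\,dt-r\,(\sqrt a\,\rho)_x\,dW^0 \tag{3.2}
$$

*in the sense of distributions.*

Define

$$
\bar\rho=\mathbb E\rho,\qquad m=\mathbb E[v\rho],\qquad \bar u=\mathbb Eu=\ell m,\qquad \alpha=\frac{\rho_x}{\rho}+\lambda .
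$$

Then $\bar\rho_t$ is the density of $X_t$, and $v_-\bar\rho\le m\le v_+\bar\rho$. Since $\rho_x=0$ a.e. on $\{\rho=0\}$, we have

$$
u_x=u\alpha,\qquad \mathbb E[\rho\alpha]=\bar\rho_x+\lambda\bar\rho. \tag{3.3}
$$

The *fine entropy* and the associated information are

$$
H(t)=\mathbb E\int\rho\log\rho,\qquad I(t)=\mathbb E\int\rho\,\alpha^2 .
$$

**Lemma 3.2.** *The function $I$ is integrable on $[s,T]$, $H$ is absolutely continuous, and*

$$
\dot H=-\tfrac12\,\mathbb E\int u\Big[(\alpha+1)(\alpha-\lambda)-r^2\big(\alpha-\tfrac\lambda2\big)^2\Big]. \tag{3.4}
$$

Next, let $\chi_1,\dots,\chi_N$ be $\mathbb G$-adapted processes with $\sum_i\chi_i=1$ and $\chi_i\ge\chi_*>0$. Suppose that their paths are Lipschitz, with a deterministic constant. Put

$$
\rho_i=\mathbb E[\chi_i\rho],\qquad u_i=\mathbb E[\chi_iu],\qquad \alpha_i=\frac{\mathbb E[\chi_i\rho\alpha]}{\rho_i},
$$

and define the *coarse entropy* $H_c=\sum_i\int\rho_i\log\rho_i$.

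**Lemma 3.3.** *The function $H_c$ is absolutely continuous, and*

$$
\dot H_c\le-\tfrac12\sum_i\int\big((u_i)_x+u_i\big)(\alpha_i-\lambda)+|\log\chi_*|\sum_i\mathbb E|\dot\chi_i|. \tag{3.5}
$$

The correlation does not appear in (3.5). The weights have finite variation, so they have no covariation with $W^0$.

## 4. McKean–Vlasov Approximation and the $\epsilon$-Calibration Property

Let $k(y)=(1-e^{-y})^+$. This function is bounded and 1-Lipschitz, and $\mathcal Dk$ is the Dirac mass at zero. If $\mu$ is the law of a log-price, then $(k*\mu)(x)$ is the price of the put with strike $e^x$, divided by the strike. Set

$$
\kappa=\log\max\{2,\ \sigma_+^2/v_-,\ v_+/\sigma_-^2\}.
$$

Choose $s\in(0,T)$ with $s^2J(s)\le1$. By (A2), there are arbitrarily small such $s$. For a.e. $t$, and for $t=s$,

$$
\|p_t\|^2\le\sup_x p_t\le\int|p_x|\le\sqrt{J(t)}. \tag{4.1}
$$

Let $\xi$ be a function of $W_s$ with density $p_s$. For $\epsilon>0$, consider (3.1) with the feedback leverage

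$$
\ell=\exp\big((-\kappa)\vee\theta\wedge\kappa\big),\qquad \theta(t,\cdot)=\frac1\epsilon\,k*\big(p_t-\operatorname{Law}(X_t)\big). \tag{4.2}
$$

The leverage rises at strikes where the model price is too low. The coefficients are bounded, Lipschitz in $x$, and Lipschitz in the law for the 1-Wasserstein distance. Picard iteration therefore gives a unique strong solution, as in [19]. Section 3 applies with the truncation of $\theta$ in place of $\theta$.

**Theorem 4.1 ($\epsilon$-Calibration).** *Assume (A1) and (A2). Then $|\theta|\le\kappa$. Hence $\ell=e^\theta$, and*

$$
\sup_{t\in[s,T],\,x\in\mathbb R}\big|k*(p_t-\bar\rho_t)\big|\le\kappa\epsilon .
$$

*Moreover, $\theta\in L^2(s,T;H^2)\cap H^1(s,T;L^2)$, $\theta(s,\cdot)=0$, and*

$$
\epsilon\,\mathcal D\theta=p-\bar\rho,\qquad 2\epsilon\,\partial_t\theta=\sigma^2p-\bar u. \tag{4.3}
$$

*Proof.* The first identity follows by applying $\mathcal D$ to (4.2). For the second, convolve the equations $\partial_tp=\frac12\mathcal D(\sigma^2p)$ and $\partial_t\bar\rho=\frac12\mathcal D\bar u$ with $k$.

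By (4.1) and Lemma 3.1, both right-hand sides in (4.3) are square integrable on $[s,T]\times\mathbb R$. So is $\theta_x=\epsilon^{-1}k'*(p-\bar\rho)$, because $k'\in L^1$. This proves the stated regularity.

On $\{\theta>\kappa\}$ we have $\bar u\ge e^\kappa v_-\bar\rho\ge\sigma_+^2\bar\rho$. Thus (4.3) gives $2\partial_t\theta\le\sigma_+^2\mathcal D\theta$ on this set. Multiplying by $(\theta-\kappa)^+$ and integrating, we get

$$
\frac d{dt}\|(\theta-\kappa)^+\|^2\le-\sigma_+^2\,\|\partial_x(\theta-\kappa)^+\|^2\le0 .
$$

Hence $\theta\le\kappa$. On $\{\theta<-\kappa\}$ we have $\bar u\le\sigma_-^2\bar\rho$, so $2\partial_t\theta\ge\sigma_-^2\mathcal D\theta$. The same argument gives $\theta\ge-\kappa$. ∎

## 5. Entropy Analysis of the Approximating System

We keep the solution of Section 4 and assume (A1) and (A2). The constants below do not depend on $\epsilon$ or $s$, and $a$ is bounded above and below by such constants. Put

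$$
\Lambda=\int\lambda^2\bar\rho+\epsilon\|\lambda_x\|^2,\qquad Z=\epsilon\|\lambda\|^2 .
$$

### 5.1. Analysis of the Leverage Equation

**Lemma 5.1.** *For a.e. $t\in[s,T]$:*

(i) $Z\le2\kappa$ *and* $\int\lambda^2p\le\Lambda+2\kappa^3$;

(ii) $\int\lambda\,\bar u_x=\int\lambda\,(\sigma^2p)_x-\dot Z$;

(iii) $\displaystyle\Lambda\le2\int\frac{(\bar\rho_x+\lambda\bar\rho)^2}{\bar\rho}+4J+2\kappa^3$.

*Proof.* (i) By (4.3),

$$
Z=-\epsilon\int\theta\,\mathcal D\theta=\int\theta(\bar\rho-p)\le2\kappa .
$$

Since $p-\bar\rho=\epsilon(\lambda_x+\lambda)$ and $\int\lambda^2\lambda_x=0$, we also have

$$
\int\lambda^2(p-\bar\rho)=\epsilon\int\theta_x\lambda^2=-2\epsilon\int\theta\lambda\lambda_x\le\epsilon\|\lambda_x\|^2+\kappa^2Z .
$$

(ii) By the regularity in Theorem 4.1, $Z$ is absolutely continuous, and

$$
\dot Z=-2\epsilon\int\lambda_x\,\partial_t\theta=\int\lambda\,(\sigma^2p-\bar u)_x .
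$$

(iii) Integration by parts gives

$$
\int\lambda\bar\rho_x=\int\lambda p_x+\int\lambda_x(p-\bar\rho)=\int\lambda p_x+\epsilon\|\lambda_x\|^2 .
$$

Expanding the square and using (i), we obtain

$$
\int\frac{(\bar\rho_x+\lambda\bar\rho)^2}{\bar\rho}\ge\Lambda+2\int\lambda p_x\ge\Lambda-\tfrac12(\Lambda+2\kappa^3)-2J. \qquad\blacksquare
$$

### 5.2. Analysis of the Fine and Coarse Entropies

The bracket in (3.4) equals

$$
(1-r^2)\big(\alpha-\tfrac\lambda2\big)^2-\tfrac14\lambda^2+\alpha-\lambda .
$$

Since $r_*<1$, this is at least $c\alpha^2-C(1+\lambda^2)$. Hence

$$
\dot H\le-c_1I+C_1(1+\Lambda). \tag{5.1}
$$

To control $\Lambda$, we introduce the following condition, for $\delta\in(0,1)$.

**(H$_\delta$)** There is a $\mathbb G$-adapted process $\hat v$ with values in $[v_-,v_+]$ and $|v-\hat v|\le\delta$. Its paths are Lipschitz, with a deterministic constant.

**Lemma 5.2.** *Under (H$_\delta$), the weights $\chi_i$ can be chosen so that $-C_\delta\le H_c\le H$ and*

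$$
\dot H_c+\tfrac12\dot Z\le-c_2\Lambda+C_2\,\delta I+C_2(1+J)+C_\delta\,\mathbb E|\dot{\hat v}|. \tag{5.2}
$$

*Here $C_\delta$ may depend on $\delta$, while $c_2$ and $C_2$ do not. If $r\equiv0$, then (H$_\delta$) is not needed, and (5.2) holds with $H_c:=H$ and without the terms containing $I$ and $\hat v$.*

*Proof.* Take a uniform grid $v_-=y_1<\dots<y_N=v_+$ of mesh at most $\delta$. Let $h_i$ be the corresponding piecewise linear hat functions, and put

$$
\chi_i=(1-\delta)h_i(\hat v)+\delta/N .
$$

Then

$$
\sum_i\chi_i(v-y_i)^2\le(4+v_+^2)\delta,\qquad \sum_i|\dot\chi_i|\le C_\delta|\dot{\hat v}|. \tag{5.3}
$$

Since $\rho_i\le\bar\rho$, Jensen's inequality gives $H_c\le\int\bar\rho\log\bar\rho\le H$. The inequality $z\log z\ge-z|x|-e^{-|x|}$, together with $\mathbb E|X_t|\le C$, gives $H\ge-C$ and $H_c\ge-C_\delta$.

By (3.3),

$$
(u_i)_x=\ell\,y_i\,\rho_i\alpha_i+\ell\,\mathbb E[\chi_i(v-y_i)\rho\alpha].
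$$

Write $I_c=\sum_i\int\rho_i\alpha_i^2$. The Cauchy–Schwarz inequality and (5.3) give

$$
\sum_i\int(u_i)_x\,\alpha_i\ge cI_c-C\sqrt{I_c}\sqrt{\delta I}\ge\tfrac c2I_c-C\delta I .
$$

Moreover,

$$
\sum_i\int(u_i)_x\lambda=\int\lambda\bar u_x,\qquad \Big|\sum_i\int u_i(\alpha_i-\lambda)\Big|\le C\big(\sqrt{I_c}+\sqrt\Lambda\big).
$$

Substituting in (3.5) and absorbing the term $\sqrt{I_c}$, we obtain

$$
\dot H_c\le-cI_c+C\delta I+\tfrac12\int\lambda\bar u_x+C(1+\sqrt\Lambda)+C_\delta\,\mathbb E|\dot{\hat v}|. \tag{5.4}
$$

By (3.3), $\sum_i\rho_i\alpha_i=\bar\rho_x+\lambda\bar\rho$. The Cauchy–Schwarz inequality and Lemma 5.1(iii) then give

$$
I_c\ge\int\frac{(\bar\rho_x+\lambda\bar\rho)^2}{\bar\rho}\ge\tfrac12\Lambda-2J-\kappa^3. \tag{5.5}
$$

By Lemma 5.1(i) and (ii),

$$
\int\lambda\bar u_x\le\sqrt{J}\,\sqrt{\Lambda+2\kappa^3}-\dot Z .
$$

Inserting these two bounds in (5.4) and applying Young's inequality proves (5.2).

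If $r\equiv0$, then (3.4) reads

$$
\dot H=-\tfrac12\mathbb E\int u\alpha^2+\tfrac12\int\lambda\bar u_x-\tfrac12\mathbb E\int u(\alpha-\lambda).
$$

This gives (5.4) with $(H,I)$ in place of $(H_c,I_c)$ and without the two terms involving $\delta$. Inequality (5.5) also holds for $I$, by (3.3), and we conclude as before. ∎

### 5.3. Analysis of the Joint System

Set

$$
M=\frac{C_1+1}{c_2},\qquad \delta_0=\min\Big\{\frac12,\ \frac{c_1}{2MC_2}\Big\}.
$$

**Theorem 5.3.** *Suppose that $r\equiv0$, or that (H$_{\delta_0}$) holds with $\mathbb E\int_0^T|\dot{\hat v}|\,dt\le\Gamma$. Then*

$$
\int_s^Tt\left(\mathbb E\int\frac{\rho_x^2}{\rho}+\int\lambda^2p\right)dt\le C\left(1+\Gamma+\int_0^TtJ\,dt\right), \tag{5.6}
$$

*with $\Gamma=0$ in the first case.*

*Proof.* Put $\mathcal E=H+M(H_c+Z/2)$. By (5.1) and (5.2),

$$
\dot{\mathcal E}\le-c_3(I+\Lambda)+C\big(1+J+\mathbb E|\dot{\hat v}|\big), \tag{5.7}
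$$

where the last term is absent if $r\equiv0$. Also $-C\le\mathcal E\le(1+M)H+M\kappa$.

We have $\mathbb E\int\rho_x^2/\rho\le2(I+\Lambda)$ and $\sup_x\rho\le\int|\rho_x|$. Thus, for every $\gamma>0$,

$$
H\le\log\mathbb E\int|\rho_x|\le\tfrac12\log\big(2(I+\Lambda)\big)\le\gamma t(I+\Lambda)+\tfrac12\log\frac1{\gamma t}.
$$

Choose $\gamma=c_3/(2+2M)$. Together with (5.7), this gives

$$
\frac d{dt}(t\mathcal E)\le-\frac{c_3}2\,t(I+\Lambda)+C\big(1+|\log t|+tJ+\mathbb E|\dot{\hat v}|\big).
$$

At the initial time, $\rho_s=p_s\le1/s$ by (4.1), so $s\mathcal E(s)\le C$. Integrate over $[s,T]$ and use $\mathcal E(T)\ge-C$. Lemma 5.1(i) then yields (5.6). ∎

## 6. Existence of a Calibrated Model

Assume (A1)–(A3). Put $v_t=v_-$ for $t<0$, and define

$$
v^n_t=n\int_{t-1/n}^tv_z\,dz .
$$

By Lebesgue's differentiation theorem, $v^n_t\to v_t$ in $L^2(\Omega)$ for a.e. $t$.

If $r\not\equiv0$, truncate $v^{\delta_0}$ to $[v_-,v_+]$, and extend and average it in the same way. This gives processes $\hat v^n$ satisfying (H$_{\delta_0}$) for $v^n$. Averaging does not increase total variation, so $\Gamma$ can be taken independent of $n$.

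Choose $s_n\downarrow0$ with $s_n^2J(s_n)\le1$. Let $X^n$ be the solution of Section 4 with data $(v^n,\ \epsilon=1/n,\ s=s_n)$. We mark its associated functions with a superscript $n$, and put $S^n=e^{X^n}$. Estimate (5.6) is uniform in $n$. Since the coefficients are uniformly bounded,

$$
\sup_n\mathbb E\sup_{s_n\le t\le T}(S^n_t)^q<\infty\quad(q\in\mathbb R),\qquad \mathbb E|S^n_t-S_0|^2\le Ct. \tag{6.1}
$$

In the rest of this section, constants may also depend on the right-hand side of (5.6).

### 6.1. Convergence of the Leverage Functions

**Lemma 6.1.** *Along a subsequence, the following hold.*

(i) *For every $t>0$, $\bar\rho^n_t\to p_t$ weakly. For every $\tau>0$, $\bar\rho^n\to p$ and $m^n\to m$ in $L^1([\tau,T]\times\mathbb R)$, where $v_-p\le m\le v_+p$.*

(ii) *The functions $\theta^n$ converge in $L^2_{\rm loc}((0,T]\times\mathbb R)$ to $\theta:=\log(\sigma^2p/m)$, and*

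$$
\int_0^Tt\int\theta_x^2\,p\,dt<\infty. \tag{6.2}
$$

*Proof.* (i) Theorem 4.1 gives $k*(p_t-\bar\rho^n_t)\to0$ uniformly. Applying $\mathcal D$ shows that $\bar\rho^n_t\to p_t$ in distributions, and hence weakly as probability measures.

For $\phi\in C_c^\infty(\mathbb R)$, the maps $t\mapsto\phi(X^n_t)$ are bounded and equicontinuous in $L^2(\Omega)$. A diagonal argument gives a subsequence along which $\phi(X^n_t)$ converges weakly in $L^2(\Omega)$ for all $\phi$ and all $t>0$. Therefore

$$
\int\phi\,m^n_t=\mathbb E[v^n_t\phi(X^n_t)]
$$

converges for a.e. $t$. Since $v_-\bar\rho^n\le m^n\le v_+\bar\rho^n$, the measures $m^n_t\,dx$ converge weakly for these $t$, to a limit between $v_-p_t$ and $v_+p_t$.

Let $G_h$ be the centered Gaussian density of variance $h$. By Scheffé's lemma and dominated convergence, $G_h*m^n$ converges in $L^1([\tau,T]\times\mathbb R)$. By (5.6),

$$
\int_\tau^T\|m^n-G_h*m^n\|_{L^1}\,dt\le C\sqrt h\int_\tau^T\mathbb E\int|\rho^n_x|\,dt\le C_\tau\sqrt h .
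$$

So $m^n$ is Cauchy in $L^1$. The same argument applies to $\bar\rho^n$.

(ii) Let $\phi\in C_c^\infty((0,T)\times\mathbb R)$. Testing the second equation in (4.3) with $\phi$ and with $\theta^n\phi$ gives, for large $n$,

$$
\iint(e^{\theta^n}m^n-\sigma^2p)\,\phi=\frac2n\iint\theta^n\,\partial_t\phi,
$$

$$
\iint(e^{\theta^n}m^n-\sigma^2p)\,\theta^n\phi=\frac1n\iint(\theta^n)^2\,\partial_t\phi .
$$

Both right-hand sides tend to zero. Put $g^n=m(e^{\theta^n}-e^\theta)$. By (i), both $g^n$ and $g^n\theta^n$ tend to zero in distributions.

Since $|g^n|\le Cp$, the convergence of $g^n$ extends to bounded measurable test functions with compact support, in particular to $\theta\phi$. Hence

$$
\iint m\,(e^{\theta^n}-e^\theta)(\theta^n-\theta)\,\phi\longrightarrow0 .
$$

For $\phi\ge0$, the integrand is at least $e^{-\kappa}v_-p\,|\theta^n-\theta|^2\phi$. As $p>0$ and the functions are uniformly bounded, this proves the convergence.

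Finally, (5.6) and the local lower bound on $p$ bound $\theta^n_x$ in $L^2_{\rm loc}$. Weak lower semicontinuity gives (6.2). ∎

### 6.2. Convergence of the Price Processes

Choose a Borel version of $\ell=e^\theta$ with values in $[\sigma_-^2/v_+,\sigma_+^2/v_-]$ that is continuous in $x$ for a.e. $t$. Put

$$
\Sigma(t,y)=y\sqrt{\ell(t,\log y)},\qquad y>0 .
$$

For $R>1$, the Cauchy–Schwarz inequality gives

$$
|\Sigma(t,y)-\Sigma(t,y')|^2\le K_R(t)\,|y-y'|,\qquad y,y'\in[1/R,R], \tag{6.3}
$$

where $K_R(t)=\int_{1/R}^R|\partial_y\Sigma|^2dy$. By (6.2), $K_R\in L^1(\tau,T)$ for every $\tau>0$.

**Lemma 6.2.** *Along the subsequence of Lemma 6.1, $S^n_T$ converges in $L^2(\Omega)$. Moreover, (2.2) with this $\ell$ has at most one positive solution.*

*Proof.* Fix $\tau>0$. For large $n$, write on $[\tau,T]$

$$
dS^n_t=\big(\sqrt{v_t}\,\Sigma(t,S^n_t)+e^n_t\big)\,dB_t,\qquad e^n_t=S^n_t\big(\sqrt{v^n\ell^n}-\sqrt{v\ell}\big)(t,X^n_t).
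$$

By Lemma 6.1,

$$
\mathbb E\int_\tau^T\big|\sqrt{\ell^n}-\sqrt\ell\big|^4(t,X^n_t)\,dt=\int_\tau^T\!\!\int\big|\sqrt{\ell^n}-\sqrt\ell\big|^4\bar\rho^n\,dt\longrightarrow0 .
$$

Together with (6.1) and $v^n\to v$, this gives

$$
\mathbb E\int_\tau^T|e^n_t|^2dt\longrightarrow0. \tag{6.4}
$$

Let $\Delta=S^n-S^{n'}$. Let $\zeta$ be the first time in $[\tau,T]$ at which either price is outside $(1/R,R)$, or $T$ if there is no such time. By (6.1), $\mathbb P(\zeta<T)\le C/R$.

For $h\in(0,1)$, take a Yamada–Watanabe function [20]. This is a convex $\psi\in C^2(\mathbb R)$ with

$$
|z|-h\le\psi(z)\le|z|,\qquad |z|\psi''(z)\le h,\qquad \psi''\le C_h .
$$

Itô's formula and (6.3) give

$$
\mathbb E|\Delta_\zeta|\le h+\mathbb E|\Delta_\tau|+h\,v_+\int_\tau^TK_R\,dt+C_h\,\mathbb E\int_\tau^T|e^n-e^{n'}|^2dt .
$$

By (6.1), $\mathbb E|\Delta_\tau|\le C\sqrt\tau$ and $\mathbb E|\Delta_T|\le\mathbb E|\Delta_\zeta|+CR^{-1/2}$. Let $n,n'\to\infty$, and then $h\to0$. We obtain

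$$
\limsup_{n,n'\to\infty}\mathbb E|\Delta_T|\le C\big(\sqrt\tau+R^{-1/2}\big).
$$

Since $\tau$ and $R$ are arbitrary, $S^n_T$ is Cauchy in $L^1$. It is bounded in $L^4$, so it converges in $L^2$.

Any two positive solutions of (2.2) satisfy the bounds (6.1). The same calculation, with no error terms, shows that their terminal values agree. Both are martingales, so they are indistinguishable. ∎

### 6.3. The Consistency Condition

**Theorem 6.3 (Main Result).** *Assume (A1)–(A3). There is a Borel function*

$$
\ell:(0,T]\times\mathbb R\to[\sigma_-^2/v_+,\ \sigma_+^2/v_-],\qquad \int_0^Tt\int|(\log\ell)_x|^2p\,dt<\infty,
$$

*with the following properties.*

(i) *Equation (2.2) has a unique positive solution $S$ on the given filtered space, and $S$ is a martingale.*

(ii) *For every $t\in(0,T]$, $\log S_t$ has the market density $p_t$.*

(iii) *The consistency condition (2.3) holds.*

*In particular, (1.1) has a strong solution that is exactly calibrated on $[0,T]$.*

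*Proof.* Take $\ell$ as in Section 6.2. By Lemma 6.2 and Doob's inequality, the martingales $S^n$ converge in $L^2$, uniformly on each $[\tau,T]$, to a continuous martingale $S$. It is positive by (6.1), and Lemma 6.1(i) gives (ii).

For a.e. $t$, the function $\Sigma(t,\cdot)$ is continuous, and $\Sigma(t,y)\le Cy$. Hence (6.1) and (6.4) allow us to pass to the limit in the stochastic integrals:

$$
S_t=S_\tau+\int_\tau^t\sqrt{v_z}\,\Sigma(z,S_z)\,dB_z .
$$

By (6.1), $S_\tau\to S_0$ in $L^2$ as $\tau\to0$. Thus $S$ solves (2.2) on $[0,T]$. Uniqueness is part of Lemma 6.2, so (i) holds.

For a.e. $t$ and every $\phi\in C_c^\infty(\mathbb R)$,

$$
\mathbb E[v_t\phi(X_t)]=\lim_n\mathbb E[v^n_t\phi(X^n_t)]=\int\phi\,m_t .
$$

By (ii), it follows that $\mathbb E[v_t\mid X_t]=(m_t/p_t)(X_t)$. Since $\ell=\sigma^2p/m$, this proves (iii). ∎

## 7. Conclusion

Calibrated LSV models exist on every finite horizon for variance processes of arbitrary bounded positive range, including correlated and rough ones, under (A1)–(A3). Conditioning on the variance environment turns the calibration equation into a Fokker–Planck equation with random coefficients and a deterministic consistency condition. Two entropy inequalities then provide compactness without a smallness assumption.

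The uniqueness in Theorem 6.3 concerns the price process for the constructed leverage. We do not prove that the leverage itself is unique. Variance processes without a floor and cap, and perfect correlation, are also not covered.

## References

1. F. Abergel and R. Tachet, A nonlinear partial integro-differential equation from mathematical finance, *Discrete Contin. Dyn. Syst.* 27 (2010).
2. D. G. Aronson, Non-negative solutions of linear parabolic equations, *Ann. Scuola Norm. Sup. Pisa* 22 (1968).
3. C. Bayer, D. Belomestny, O. Butkovsky and J. Schoenmakers, A reproducing kernel Hilbert space approach to singular local stochastic volatility McKean–Vlasov models, *Finance Stoch.* 28 (2024).
4. R. Carmona, F. Delarue and D. Lacker, Mean field games with common noise, *Ann. Probab.* 44 (2016).
5. M. F. Djete, Non-regular McKean–Vlasov equations and calibration problem in local stochastic volatility models, preprint, 2022.
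6. B. Dupire, Pricing with a smile, *Risk* 7 (1994).
7. P. K. Friz, B. Jourdain, T. Wagenhofer and A. Zhou, On the weak error for local stochastic volatility models, preprint, 2025.
8. J. Guyon and P. Henry-Labordère, *Nonlinear Option Pricing*, Chapman & Hall/CRC, 2014.
9. I. Gyöngy, Mimicking the one-dimensional marginal distributions of processes having an Itô differential, *Probab. Theory Related Fields* 71 (1986).
10. B. Jourdain and A. Zhou, Existence of a calibrated regime switching local volatility model, *Math. Finance* 30 (2020).
11. A. Jüngel, The boundedness-by-entropy method for cross-diffusion systems, *Nonlinearity* 28 (2015).
12. N. V. Krylov, A relatively short proof of Itô's formula for SPDEs and its applications, *Stoch. Partial Differ. Equ. Anal. Comput.* 1 (2013).
13. T. G. Kurtz and J. Xiong, Particle representations for a class of nonlinear SPDEs, *Stochastic Process. Appl.* 83 (1999).
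14. D. Lacker, M. Shkolnikov and J. Zhang, Inverting the Markovian projection, with an application to local stochastic volatility models, *Ann. Probab.* 48 (2020).
15. A. Lipton, The vol smile problem, *Risk* 15 (2002).
16. G. J. Minty, Monotone (nonlinear) operators in Hilbert space, *Duke Math. J.* 29 (1962).
17. S. Mustapha, Strong existence and uniqueness of a calibrated local stochastic volatility model, preprint, 2024.
18. M. Nourian and P. E. Caines, $\epsilon$-Nash mean field game theory for nonlinear stochastic dynamical systems with major and minor agents, *SIAM J. Control Optim.* 51 (2013); arXiv:1209.5684.
19. A.-S. Sznitman, Topics in propagation of chaos, in *Lecture Notes in Math.* 1464, Springer, 1991.
20. T. Yamada and S. Watanabe, On the uniqueness of solutions of stochastic differential equations, *J. Math. Kyoto Univ.* 11 (1971).

## Appendix A: Proof of Lemma 3.1

In this appendix, constants may also depend on the bound and the Lipschitz constant of $\theta$.

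Let $\mu_t$ be the conditional law obtained by integrating out $W$. Apply Itô's formula to $\phi(X_t)$, integrate out $W$, and use the stochastic Fubini theorem. This shows that $\mu$ satisfies (3.2) as a measure-valued equation.

Following [13], write $\nu^h=G_h*\nu$ for a finite measure $\nu$. Then

$$
\frac d{dt}\mathbb E\|\mu^h\|^2=-\mathbb E\int\mu^h_x\big((a\mu)^h_x+(a\mu)^h\big)+\mathbb E\big[r^2\|(\sqrt a\,\mu)^h_x\|^2\big].
$$

We have $|zG_h'(z)|\le CG_{2h}(z)$. Since $\mu\ge0$, for each of the Lipschitz coefficients $b=a$ and $b=\sqrt a$,

$$
|(b\mu)^h_x-b\,\mu^h_x|\le C\mu^{2h},\qquad \|\mu^{2h}\|\le\|\mu^h\| .
$$

The leading terms in the energy identity add up to $-\mathbb E\int(1-r^2)a\,|\mu^h_x|^2$. Young's inequality therefore gives

$$
\frac d{dt}\mathbb E\|\mu^h\|^2+c\,\mathbb E\|\mu^h_x\|^2\le C\,\mathbb E\|\mu^h\|^2 .
$$

The initial density is in $L^2$. By Gronwall's lemma,

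$$
\sup_t\mathbb E\|\mu^h_t\|^2+\mathbb E\int_s^T\|\mu^h_x\|^2dt
$$

is bounded uniformly in $h$. Letting $h\to0$ proves the lemma. ∎

## Appendix B: Proofs of Lemmas 3.2 and 3.3

We use the following form of Itô's formula [12]. Let $z$ be adapted, with $\mathbb E\|z_s\|^2+\mathbb E\int_s^T\|z\|_{H^1}^2dt<\infty$. Suppose that

$$
dz=(F_x+j)\,dt+g\,dW^0
$$

in distributions, where $F,j,g$ are progressively measurable and square integrable in $(\omega,t,x)$. Then $z$ has an $L^2$-continuous version. For every $\beta\in C^2(\mathbb R)$ with $\beta(0)=\beta'(0)=0$ and bounded $\beta''$,

$$
\mathbb E\int\beta(z_t)-\mathbb E\int\beta(z_s)=\mathbb E\int_s^t\!\!\int\Big[\beta''(z)\big(\tfrac12g^2-z_xF\big)+\beta'(z)j\Big]dt'. \tag{B.1}
$$

For $\eta>0$, we apply this to the even extension of

$$
\beta_\eta(z)=(z+\eta)\log(1+z/\eta)-z,\qquad z\ge0 .
$$

Its second derivative is $1/(z+\eta)$, and

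$$
\beta_\eta(z)+(1+\log\eta)z=z\log(z+\eta)+\eta\log(1+z/\eta). \tag{B.2}
$$

Consider a nonnegative, possibly random, function $z$ with $\mathbb E\int\big(z^2+(1+|x|)z\big)<\infty$. As $\eta\downarrow0$, the expected integral of (B.2) tends to $\mathbb E\int z\log z$, which is finite. Indeed, the first term converges monotonically, while the second tends to zero and lies between $0$ and $z$.

*Proof of Lemma 3.2.* Apply (B.1) with

$$
z=\rho,\qquad F=\tfrac12u(\alpha+1),\qquad g=-r\sqrt a\,\rho\big(\alpha-\tfrac\lambda2\big),\qquad j=0 .
$$

Mass is conserved, so by (B.2) the left-hand side tends to $H(t)-H(s)$. The integrand on the right is

$$
-\tfrac12\,\frac{\rho}{\rho+\eta}\,u\,Q,
$$

where $Q$ is the bracket in (3.4).

For the fixed $\theta$ under consideration, $\lambda$ is bounded. Hence $Q\ge c\alpha^2-C'$ for some finite $C'$. Monotone convergence, applied to $u(Q+C')$, gives both the integrability of $I$ and (3.4). ∎

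*Proof of Lemma 3.3.* Multiply (3.2) by $\chi_i$, apply the product rule, and take expectations. This gives

$$
\partial_t\rho_i=\tfrac12\mathcal Du_i+j_i,\qquad j_i=\mathbb E[\dot\chi_i\rho].
$$

We have

$$
\sum_ij_i=0,\qquad \int|j_i|\le\mathbb E|\dot\chi_i|,\qquad \chi_*\bar\rho\le\rho_i\le\bar\rho,\qquad (\rho_i)_x=\rho_i(\alpha_i-\lambda).
$$

Apply (B.1) to each $\rho_i$, with $g=0$, and sum over $i$. The total mass is one, so the left-hand side tends to $H_c(t)-H_c(s)$. The integrand on the right equals

$$
-\tfrac12\sum_i\frac{\rho_i}{\rho_i+\eta}\big((u_i)_x+u_i\big)(\alpha_i-\lambda)+\sum_ij_i\log\frac{\rho_i+\eta}{\bar\rho+\eta}.
$$

By the Cauchy–Schwarz inequality, the first sum is dominated by a constant times $\mathbb E[\rho(1+\alpha^2+\lambda^2)]$. This is integrable by Lemma 3.2. The second sum is bounded in absolute value by $|\log\chi_*|\sum_i|j_i|$. Dominated convergence proves the absolute continuity of $H_c$ and (3.5). ∎

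## Appendix C: Proof of Proposition 2.1

(i) Equation (2.1) has a unique strong solution. Its forward equation is

$$
\partial_tp=\tfrac12\big(\sigma^2p_x+[(\sigma^2)_x+\sigma^2]p\big)_x ,
$$

which is uniformly parabolic with bounded coefficients. By Aronson's theorem [2], its fundamental solution satisfies, for some $K>1$,

$$
K^{-1}t^{-1/2}e^{-K|x-\log S_0|^2/t}\le p_t(x)\le Kt^{-1/2}e^{-|x-\log S_0|^2/(Kt)} .
$$

This gives the local lower bound. It also shows that $p_t\in L^2$, and that $H(t)=\int p_t\log p_t$ satisfies $|H(t)|\le C(1+|\log t|)$.

Apply Lemmas 3.1 and 3.2 on $[s,T]$, with $v\equiv1$, $r\equiv0$, $\ell=\sigma^2$ and $\xi=\hat X_s$. Since $\lambda$ is bounded, we obtain $\dot H\le-cJ+C$, with constants depending also on the Lipschitz constant of $\sigma$. Multiplying by $t$ and integrating gives

$$
c\int_s^TtJ\,dt\le C+sH(s)-TH(T)+\int_s^TH\,dt .
$$

The right-hand side remains bounded as $s\to0$, which proves (A2).

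(ii) In the first case take $v^\delta=v$. In the second, let $\tau_0=0$, and let $\tau_{j+1}$ be the first time after $\tau_j$ at which $|v_t-v_{\tau_j}|=\delta$. Put $v^\delta=v_{\tau_j}$ on $[\tau_j,\tau_{j+1})$.

If $[v]_\gamma$ denotes the Hölder seminorm, then $v^\delta$ has at most $T([v]_\gamma/\delta)^{1/\gamma}$ jumps in $[0,T]$, each of size $\delta$. Its expected total variation is therefore finite. ∎
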